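\documentclass{amsart}

\usepackage{amssymb,amsmath,booktabs,parskip}
\usepackage{hyperref}

\newcommand{\PP}{{\bf P}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Qbar}{\overline{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\rk}{\mathop{\rm rank}\nolimits}
\newcommand{\Gal}{\mathop{\rm Gal}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[Counterexamples to the predicted rank bounds with prescribed torsion]
{Two elliptic K3 surfaces and base changes of ranks $10$ and $8$:
counterexamples over $\Q$ to the predicted rank bounds
with prescribed torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For each of Mazur's fifteen torsion groups, the heuristic of Park, Poonen,
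Voight and Wood predicts a bound on the ranks that occur infinitely often
among elliptic curves over~$\Q$ with that torsion group.
The predicted bound is $9$ for $(\Z/2\Z)^2$ and $7$ for $\Z/4\Z$.
We prove that both predictions are false: there are infinitely many elliptic
curves over~$\Q$ with torsion group $(\Z/2\Z)^2$ and rank at least~$10$,
and infinitely many with torsion group $\Z/4\Z$ and rank at least~$8$.
The previous records for infinite families were $8$ and~$6$.
Each family is explicit. It is parametrized by an elliptic curve of positive
rank, over which the Mordell--Weil group of a K3 surface of Picard number~$20$
contributes twice.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

In \cite{PPVW}, Park, Poonen, Voight and Wood proposed a model for the ranks
of elliptic curves over~$\Q$, which has become one of the main reasons to
believe that these ranks are bounded. It predicts that only finitely many
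curves have rank greater than~$21$. It also predicts \cite[\S8.3]{PPVW} that
only finitely many curves with torsion group $(\Z/2\Z)^2$ have rank greater
than~$9$, and only finitely many with torsion group $\Z/4\Z$ have rank greater
than~$7$. We disprove the last two predictions.

\begin{theorem}
\label{thm:22}
There are infinitely many elliptic curves over~$\Q$, with pairwise distinct
$j$-invariants, that have torsion group $(\Z/2\Z)^2$ and rank at least~$10$.
\end{theorem}

\begin{theorem}
\label{thm:4}
There are infinitely many elliptic curves over~$\Q$, with pairwise distinct
$j$-invariants, that have torsion group $\Z/4\Z$ and rank at least~$8$.
\end{theorem}

Both follow from the next theorem, because the two families in it have
nonconstant $j$-invariant.

\begin{theorem}
\label{thm:explicit}
a) There are infinitely many $t \in \Q$ for which the four numbers
\[
299\,(191-137t), \quad 299\,(1114-1073t), \quad
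7\,(191+137t), \quad 7\,(1114+1073t)
\]
lie in a single class of $\Q^*/\Q^{*2}$. For all but finitely many such~$t$,
the curve
\be
\label{eq:famA}
y^2 = x \bigl(x + 52325\,(361-289t^2)\bigr) \bigl(x + 52325\,(100-225t^2)\bigr)
\ee
has torsion group $(\Z/2\Z)^2$ and rank at least~$10$ over~$\Q$.
\\
b) There are infinitely many $t \in \Q$ for which the four numbers
\[
3152-t, \quad 1073+t, \quad 3152+t, \quad 1073-t
\]
lie in a single class of $\Q^*/\Q^{*2}$. For all but finitely many such~$t$,
the curve
\be
\label{eq:famB}
y^2 = x\,(x+t^2-448^2)^2 + 1040^2 x^2
\ee
has torsion group $\Z/4\Z$ and rank at least~$8$ over~$\Q$.
\end{theorem}

We recall where the predicted bounds come from. In the model, a curve of
height~$H$ has rank at least~$n$ with probability $H^{-(n-1)/24+o(1)}$.
By Harron and Snowden~\cite{HS}, the number of curves of height at most~$H$
with a given torsion group has order of magnitude $H^e$, where $e = 5/6$ for
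the trivial group, $e=1/3$ for $(\Z/2\Z)^2$, and $e=1/4$ for $\Z/4\Z$.
The expected number of curves of rank at least~$n$ is then finite once
$n > 24e+1$. This gives the bounds $21$, $9$ and~$7$.

In \cite{PPVW} the fifteen bounds are compared with the known infinite
families~\cite{Dujella}, and are found to be close to the records and never
below them. For trivial torsion the published record is Elkies's
$19$ \cite{Elkies:MFO,Elkies:17}. For $(\Z/2\Z)^2$ and $\Z/4\Z$ the records are
$8$ and~$6$ \cite{Dujella,Elkies:MFO}. Dujella and Peral have reached rank~$6$
with torsion group $\Z/4\Z$ already over $\Q(t)$; their search for a further
quadratic section on these curves found none~\cite{DP:joint}. For several
other groups the predicted bound is attained, most recently for
$\Z/5\Z$~\cite{DP:5}. It was known that the direct analogue of the model fails
over some number fields \cite[\S12]{PPVW}, but to our knowledge none of the
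fifteen bounds over~$\Q$ had been exceeded.

Our theorems do not decide whether infinitely many curves over~$\Q$ have rank
greater than~$21$, or whether ranks are bounded. Our families are also sparse:
the number of their members of height at most~$H$ grows like a power of
$\log H$, so they do not conflict with the exponents of~$H$ that the model
predicts for smaller ranks. What they show is that the argument that yields
the bound~$21$ can yield a false finiteness statement, even for curves
over~$\Q$ without complex multiplication.

We follow the plan of Elkies \cite{Elkies:MFO,Elkies:17}: start from an
elliptic K3 surface of large Picard number over~$\Q$, and pass to a
multiquadratic cover of the base that has genus~$1$ and positive rank.
Our covers have degree~$8$ and four branch points, as in N\'eron's construction
of curves of rank~$11$ (see \cite[Lecture~I]{Elkies:MFO}).

In Elkies's construction each quadratic base change adds one to the rank.
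We gain more by letting the K3 surface be a quadratic \emph{twist} of a
rational elliptic surface~$\EE$ with full $2$-torsion. The Legendre parameter
of~$\EE$ has degree~$2$ on the base, so the base has an involution preserving
the $j$-invariant. This involution carries the K3 twist to a second twist of
the same rank, and one cover of genus~$1$ trivializes both. Two rational
elliptic surfaces contribute one more point each. The totals are
\[
10 = 4+4+1+1 \qquad\text{and}\qquad 8 = 3+3+1+1.
\]
Symmetries of the base have been used before to carry one quadratic section to
another; see for instance \cite[\S4]{DP:joint}.

Section~\ref{s:surfaces} exhibits the surfaces and their sections, and proves
the sections independent by $2$-descent. Section~\ref{s:base} constructs the
covers, shows that they have infinitely many rational points, and determines
the torsion groups of the fibers. All the identities involve small enough
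numbers to be checked by hand. For convenience we also list the sections in
GP/PARI syntax.

\section{Two elliptic K3 surfaces of Mordell--Weil ranks $4$ and $3$ over $\Q$}
\label{s:surfaces}

Let $K = \Q(t)$, and for $p \in K$ write $\bar p(t) = p(-t)$.
We work with curves
\be
\label{eq:E}
\EE: y^2 = x(x+f)(x+g),
\ee
where $f,g \in \Q[t]$ are even polynomials of degree at most~$2$.
We set $h = f-g$. For $d \in K^*$, the quadratic twist of $\EE$ by~$d$ is
\be
\label{eq:Ed}
\EE^d: d\,y^2 = x(x+f)(x+g).
\ee
To specify a point of $\EE^d(K)$ up to sign we give $x$, $x+f$ and $x+g$ in
factored form, so that their product is visibly $d$ times a square.

\subsection{The first surface.}
\label{ss:A}

\begin{theorem}
\label{thm:A}
Let
\[
f = 52325\,(361-289t^2), \qquad g = 52325\,(100-225t^2),
\]
\[
r = 191-137t, \qquad s = 1114-1073t.
\]
Then $\EE^{rs}(K)$ has rank at least~$4$, and each of $\EE(K)$ and
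$\EE^{2093 s \bar s}(K)$ has rank at least~$1$.
\end{theorem}

{\em Proof}\/: We exhibit the points here, and check their independence in
\S\ref{ss:descent}. Put
\begin{align*}
a &= 9r+4s = 325\,(19-17t), & a' &= 121r-18s = 161\,(19+17t), \\
b &= s-4r = 175\,(2-3t), & b' &= 784r-121s = 7475\,(2+3t).
\end{align*}
Then
\begin{align*}
f &= aa' = 1089r^2 + 322rs - 72s^2, \\
g &= bb' = -3136r^2 + 1268rs - 121s^2, \\
h &= 52325\,(261-64t^2) = 4225r^2 - 946rs + 49s^2.
\end{align*}
Also put $F = 1040r^2+167rs-63s^2$. The four points of $\EE^{rs}(K)$ are
\[
\renewcommand{\arraystretch}{1.9}
\begin{array}{c|ccc}
 & x & x+f & x+g \\ \hline
P_1 & -4sa' & 9ra' & -49\,(8r-s)^2 \\
P_2 & -9ra' & 4sa' & -(65r-11s)^2 \\
P_3 & \frac{121}{4}\,ab & \frac{49}{4}\,sa & \frac{4225}{4}\,rb \\
P_4 & \dfrac{F^2}{576\,rs} & \dfrac{h\,(16r+9s)^2}{576\,rs}
    & \dfrac{h\,(16r-9s)^2}{576\,rs}
\end{array}
\]
The first three rows are identities between quadratic forms in $r$ and~$s$.
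The last follows from $(16r+9s)^2-(16r-9s)^2 = 576\,rs$ together with
\begin{align*}
h\,(16r+9s)^2 &= 1081600r^4 + 974624r^3s + 82321r^2s^2 - 62514rs^3 + 3969s^4, \\
F^2 &= 1081600r^4 + 347360r^3s - 103151r^2s^2 - 21042rs^3 + 3969s^4,
\end{align*}
whose difference is $576\,rsf$.

The points $Q_1 \in \EE(K)$ and $Q_2 \in \EE^{2093 s\bar s}(K)$ are
\[
\renewcommand{\arraystretch}{1.7}
\begin{array}{c|ccc}
 & x & x+f & x+g \\ \hline
Q_1 & -\bigl(\frac{15}{17}\bigr)^2 f & \bigl(\frac{8}{17}\bigr)^2 f
    & -\bigl(\frac{52325}{17}\bigr)^2 \\
Q_2 & \bigl(\frac{56}{33}\bigr)^2 f & \bigl(\frac{65}{33}\bigr)^2 f
    & \bigl(\frac{5}{33}\bigr)^2 \cdot 2093\,s\bar s
\end{array}
\]
For the last column we use $52325 = 25 \cdot 2093 = 225\cdot 361 - 100\cdot 289$
and
\[
56^2\,(361-289t^2) + 33^2\,(100-225t^2) = 1114^2 - 1073^2t^2 = s \bar s.
\]

In GP/PARI syntax, the six $x$-coordinates and the corresponding twists are
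{\small
\begin{verbatim}
{ r = 191 - 137*t;  s = 1114 - 1073*t;
  f = 52325*(361 - 289*t^2);  g = 52325*(100 - 225*t^2);
  X = [ -4*s*(121*r - 18*s), -9*r*(121*r - 18*s),
        121/4*(9*r + 4*s)*(s - 4*r),
        (1040*r^2 + 167*r*s - 63*s^2)^2/(576*r*s),
        -225/289*f, 3136/1089*f ];
  D = [ r*s, r*s, r*s, r*s, 1, 2093*s*subst(s,t,-t) ] }
\end{verbatim}
}

\subsection{The second surface.}
\label{ss:B}

\begin{theorem}
\label{thm:B}
Let
\[
f = -520^2, \qquad g = -(t^2+264^2), \qquad r = 3152-t, \qquad s = 1073+t.
\]
Then $\EE^{rs}(K)$ has rank at least~$3$, and each of $\EE(K)$ and
$\EE^{s \bar s}(K)$ has rank at least~$1$.
\end{theorem}

{\em Proof}\/: Here $h = t^2-448^2$ and $r+s = 65^2$. The following table gives
points $P_1,P_2,P_3 \in \EE^{rs}(K)$, $Q_1 \in \EE(K)$ and
$Q_2 \in \EE^{s\bar s}(K)$:
\[
\renewcommand{\arraystretch}{1.7}
\begin{array}{c|ccc}
 & x & x+f & x+g \\ \hline
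P_1 & 64s & -64r & -(t-32)^2 \\
P_2 & \bigl(\frac{8}{65}\bigr)^2 (s-r)^2 & -\bigl(\frac{16}{65}\bigr)^2 rs
    & -\bigl(\frac{3}{65}\bigr)^2 (21t+1408)^2 \\
P_3 & \bigl(\frac{5}{13}\bigr)^2 (t-1800)^2
    & \bigl(\frac{5}{13}\bigr)^2 r\,(448-t)
    & \bigl(\frac{12}{13}\bigr)^2 s\,(448-t) \\ \hline
Q_1 & 264^2 & -448^2 & -t^2 \\
Q_2 & 1105^2 & 975^2 & s \bar s
\end{array}
\]
Each row is a pair of identities between polynomials of degree at most~$2$.
Again the independence is checked in \S\ref{ss:descent}. In GP/PARI syntax:
{\small
\begin{verbatim}
{ r = 3152 - t;  s = 1073 + t;  f = -520^2;  g = -(t^2 + 264^2);
  X = [ 64*s, (8/65*(s - r))^2, (5/13*(t - 1800))^2, 264^2, 1105^2 ];
  D = [ r*s, r*s, r*s, 1, s*subst(s,t,-t) ] }
\end{verbatim}
}

The quotient of this curve $\EE$ by its $2$-torsion point $(0,0)$ is
$y^2 = x\bigl(x^2 - 2(f+g)x + h^2\bigr)$. Since $-2(f+g) = 2h+1040^2$, the
quotient is
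\be
\label{eq:Eprime}
\EE': y^2 = x(x+h)^2 + 1040^2x^2,
\ee
which is the curve~(\ref{eq:famB}). The line $y = -1040x$ passes through
$(0,0)$ and is tangent to $\EE'$ at $R = (-h, 1040h)$.
Hence $2R = (0,0)$, and $R$ has order~$4$.

\subsection{Independence of the sections.}
\label{ss:descent}

The usual $2$-descent \cite[Prop.~X.1.4]{Silverman:AEC}, applied to the model
$Y^2 = X(X+df)(X+dg)$ of $\EE^d$ with $X = dx$, gives a homomorphism
\[
\delta: \EE^d(K) \to (K^*/K^{*2})^2, \qquad
\delta(x,y) = \bigl(dx,\; d(x+g)\bigr) \quad \text{for } x \neq 0, -g.
\]
Its values at the $2$-torsion points $T = (0,0)$ and $T' = (-f,0)$ are
\[
\delta(T) = (fg,\, dg), \qquad \delta(T') = (-df,\, -dh).
\]

\begin{lemma}
\label{lem:descent}
Let $P_1,\ldots,P_n \in \EE^d(K)$. If
$\delta(T), \delta(T'), \delta(P_1),\ldots,\delta(P_n)$ are linearly
independent over~$\F_2$, then $P_1,\ldots,P_n$ are independent over~$\Z$.
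\end{lemma}

{\em Proof}\/: Let $G$ be the group generated by $T$, $T'$ and the~$P_i$.
By hypothesis $G/2G$ has dimension $n+2$. This dimension also equals
$\rk G + \dim G[2] = \rk G + 2$. Hence $G$ has rank~$n$.\qed

We now complete the proofs of Theorems \ref{thm:A} and~\ref{thm:B}.
The following tables give the values of~$\delta$ for $d = rs$, with the first
surface on the left and the second on the right.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}[t]{c|cc}
T   & aa'b\,\underline{b'} & rs\,bb' \\
P_3 & rs\,a\,\underline{b} & sb \\
T'  & -rs\,\underline{a}\,a' & -rs\,h \\
P_4 & 1 & \underline{h} \\
P_1 & -\underline{r}\,a' & -rs \\
P_2 & -\underline{s}\,a' & -rs
\end{array}
\qquad\quad
\begin{array}[t]{c|cc}
T   & \underline{t^2+264^2} & -rs\,(t^2+264^2) \\
T'  & rs & rs\,(448-t)\,\underline{(448+t)} \\
P_3 & rs & r\,\underline{(448-t)} \\
P_2 & r\,\underline{s} & -rs \\
P_1 & \underline{r} & -rs
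\end{array}
\]
Within each table, the distinct polynomial factors shown are irreducible
over~$\Q$ and pairwise coprime. The factor underlined in each row does not
occur lower down in the same column. So the rows are independent, and
Lemma~\ref{lem:descent} gives $\rk \EE^{rs}(K) \geq 4$ for the first surface
and $\rk \EE^{rs}(K) \geq 3$ for the second.

Next let $Q$ be one of the four points called $Q_1$ or~$Q_2$, and let $d$ be
its twist. Then
\begin{align*}
\delta(Q_1) &= (-f,\,-1), & \delta(Q_2) &= (2093\,s\bar s f,\,1)
  && \text{for the first surface,} \\
\delta(Q_1) &= (1,\,-1), & \delta(Q_2) &= (s\bar s,\,1)
  && \text{for the second.}
\end{align*}
In each case $g$ and $h$ are squarefree, nonconstant, and prime to each other
and to~$d$, while the second entry of $\delta(Q)$ is constant. The second
entries therefore show that a relation among $\delta(T)$, $\delta(T')$ and
$\delta(Q)$ can involve neither $\delta(T)$ nor $\delta(T')$. Since $\delta(Q)$
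is nontrivial in $(K^*/K^{*2})^2$, there is no relation. By
Lemma~\ref{lem:descent}, $Q$ has infinite order.
This proves Theorems \ref{thm:A} and~\ref{thm:B}.\qed

{\bf Remark.} In both cases $\EE^{rs}$ is an elliptic K3 surface. Its singular
fibers are $2\,{\rm I}_0^* + 6\,{\rm I}_2$ in the first case and
$2\,{\rm I}_0^* + {\rm I}_4 + 4\,{\rm I}_2$ in the second, so its trivial
lattice has rank $16$ or~$17$ respectively. By the Shioda--Tate formula the
ranks $4$ and~$3$ are thus exact, and both surfaces have Picard number~$20$.

Geometrically, such fibrations arise on double covers of the plane branched
along six lines (compare~\cite{Kloosterman}). We found the two equations by
imposing one section at a time in this four-dimensional family. The choice of
sections was guided by a lattice calculation, which pointed to the
discriminants $-232$ and $-148$ of class number~$2$.
None of the proofs depends on that calculation.

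\section{Base changes that use each K3 surface twice}
\label{s:base}

We treat the two surfaces together. Define linear polynomials $\ell_i$ and a
rational number $t_0$ by
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{lll}
(\ell_1,\ell_2,\ell_3,\ell_4) = (299r,\ 299s,\ 7\bar r,\ 7\bar s),
  & t_0 = 2/3 & \text{for the first surface,} \\
(\ell_1,\ell_2,\ell_3,\ell_4) = (r,\ s,\ \bar r,\ \bar s),
  & t_0 = 448 & \text{for the second.}
\end{array}
\]
These are the polynomials in Theorem~\ref{thm:explicit}. Their roots are the
four distinct numbers $\pm\rho$, $\pm\sigma$, where $\rho$ is the root of~$r$
and $\sigma$ is the root of~$s$. Let $C/\Q$ be the smooth projective curve with
function field
\be
\label{eq:L}
L = K\bigl(\sqrt{\ell_1\ell_2},\ \sqrt{\ell_1\ell_3},\ \sqrt{\ell_1\ell_4}\bigr).
\ee
The three products are independent modulo squares even in $\Qbar(t)$, so $C$ is
geometrically irreducible and $t: C \to \PP^1$ is Galois with group
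$(\Z/2\Z)^3$. This map has ramification index~$2$ above $\pm\rho$ and
$\pm\sigma$, and is unramified elsewhere. By the Riemann--Hurwitz formula,
$C$ has genus~$1$. A rational number $t \neq \pm\rho, \pm\sigma$ lifts to
$C(\Q)$ if and only if the four values $\ell_i(t)$ lie in one class of
$\Q^*/\Q^{*2}$, and then it has $8$ rational preimages.

\begin{lemma}
\label{lem:rank}
The group $\EE(L)$ has rank at least~$10$ for the first surface,
and at least~$8$ for the second.
\end{lemma}

{\em Proof}\/: Consider the four elements
\[
d = 1, \quad \ell_1\ell_2, \quad \ell_3\ell_4, \quad \ell_2\ell_4
\]
of $K^*$. Each is a square in~$L$. The map $(x,y) \mapsto (x, y\sqrt d)$ embeds
$\EE^d(K)$ in the part of $\EE(L)$ on which $\Gal(L/K)$ acts by the character
attached to~$\sqrt d$. The four characters are distinct, so the rank of
$\EE(L)$ is at least the sum of the ranks of the four groups $\EE^d(K)$.

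Modulo squares, $\ell_1\ell_2$ is $rs$ and $\ell_3\ell_4$ is $\bar r\bar s$.
Because $f$ and $g$ are even, $(x,y) \mapsto (\bar x,\bar y)$ is a group
isomorphism from $\EE^{rs}(K)$ to $\EE^{\bar r\bar s}(K)$. Finally
$\ell_2\ell_4$ is $2093\,s\bar s$ for the first surface and $s\bar s$ for the
second. By Theorems \ref{thm:A} and~\ref{thm:B}, the sum of the ranks is at
least $1+4+4+1$ in the first case and $1+3+3+1$ in the second.\qed

Twice below we use Mazur's theorem~\cite{Mazur}: the torsion group of an
elliptic curve over~$\Q$ is either $\Z/n\Z$ with $n \leq 10$ or $n = 12$, or
$(\Z/2\Z) \times (\Z/2n\Z)$ with $n \leq 4$.

\begin{prop}
\label{prop:infinite}
For both surfaces, $C(\Q)$ is infinite.
\end{prop}

{\em Proof}\/: The values of $\ell_1,\ldots,\ell_4$ at $\pm t_0$ are as follows.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|cc}
 & t = t_0 & t = -t_0 \\ \hline
\text{first surface}
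 & \frac13\,(299^2,\ 598^2,\ 77^2,\ 196^2)
 & \frac{2093}{3}\,(11^2,\ 28^2,\ 1^2,\ 2^2) \\
\text{second surface}
 & (52^2,\ 39^2,\ 60^2,\ 25^2) & (60^2,\ 25^2,\ 52^2,\ 39^2)
\end{array}
\]
So $C$ has at least $16$ rational points. (The fibers of $\EE$ at $\pm t_0$ are
singular, but this does not affect the argument.) Taking one of them as origin
makes $C$ an elliptic curve over~$\Q$.

Suppose that $C(\Q)$ is finite. By Mazur's theorem it is then
$(\Z/2\Z) \times (\Z/8\Z)$. Choose a Weierstrass model in which $(0,0)$ is the
point of order~$2$ that lies in $4C(\Q)$. By $2$-descent, the model has the
form
\[
y^2 = x(x+u^2)(x+v^2) \qquad (u,v \in \Q^*).
\]
The halves of $(0,0)$ have $x = \pm uv$. One of them lies in $2C(\Q)$, so one
of $\pm uv$ is a square. Thus $C$ has a Legendre parameter $u^2/v^2$ that is
the fourth power of a rational number.

On the other hand, $C$ is a Galois cover, with group $(\Z/2\Z)^2$, of the curve
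$\Gamma: z^2 = \ell_1\ell_2\ell_3\ell_4$. Both curves have genus~$1$, so the
cover is unramified and $\Gamma \cong C/C[2] \cong C$ over~$\Qbar$. The
Legendre parameters of~$C$ are therefore the cross-ratios of the four points
$\pm\rho,\pm\sigma$. Up to sign, each cross-ratio is a quotient of two of the
three numbers
\[
(\rho+\sigma)^2, \qquad (\rho-\sigma)^2, \qquad 4\rho\sigma.
\]
Write $|\rho/\sigma| = m/n$ with $m>n$ positive integers. If some cross-ratio
is a fourth power, then $mn$ or $m^2-n^2$ is a square.

For the first surface we may take $m = 191 \cdot 1073$ and $n = 137 \cdot 1114$.
The prime $191$ divides $mn$ exactly once, and $7$ divides $m^2-n^2$ exactly
once, because
\[
m+n = 3^3 \cdot 17 \cdot 19 \cdot 41, \qquad m-n = 5^2 \cdot 7 \cdot 13 \cdot 23.
\]
For the second surface $m = 3152 = 2^4 \cdot 197$ and $n = 1073 = 29 \cdot 37$,
with $m+n = 65^2$ and $m-n = 3^3 \cdot 7 \cdot 11$. In neither case is $mn$ or
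$m^2-n^2$ a square. This contradiction proves the proposition.\qed

For $c \in C(\Q)$, let $\EE_c$ and $\EE'_c$ denote the fibers at $t(c)$.
We ignore the finitely many $c$ for which $t(c) = \infty$ or the fiber is
singular.

\begin{lemma}
\label{lem:torsion}
For all but finitely many $c \in C(\Q)$, the torsion group of $\EE_c(\Q)$ is
$(\Z/2\Z)^2$ in the case of the first surface, and the torsion group of
$\EE'_c(\Q)$ is $\Z/4\Z$ in the case of the second.
\end{lemma}

{\em Proof}\/: In each case the torsion group contains the stated group.
We show that if it is larger, then $c$ lifts to a rational point on one of
finitely many geometrically irreducible ramified covers of~$C$. Such a cover
has genus at least~$2$, and so has finitely many rational points by Faltings'
theorem~\cite{Faltings}. By Mazur's theorem, a larger torsion group either has
a larger $2$-primary part or contains a point of order~$3$.

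Suppose that the $2$-primary part is larger. For the first surface, some point
of order~$2$ then lies in $2\EE_c(\Q)$, so one of $fg$, $fh$, $-gh$ takes a
square value at~$c$. For the second surface, either $\EE'_c$ has full
$2$-torsion, and then $fg$ takes a square value at~$c$; or $R$ lies in
$2\EE'_c(\Q)$, and then its $x$-coordinate $-h$ does. Each of these polynomials
has a simple root other than $\pm\rho,\pm\sigma$. Its square root therefore
defines a ramified double cover of~$C$.

Suppose that there is a rational point of order~$3$. A $2$-isogeny identifies
the $3$-torsion subgroups, so in either case $c$ lifts to the degree-$4$ cover
of~$C$ that parametrizes subgroups of order~$3$ in~$\EE$. The curve $\EE$ is a
quadratic twist of the Legendre curve with parameter $\lambda = f/g$, and
$\Qbar(\lambda) = \Qbar(t^2)$. The Galois group over $\Qbar(\lambda)$ acts on
the four subgroups of order~$3$ as ${\rm PSL}_2(\F_3) \cong A_4$, because
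$\Gamma(2)$ maps onto ${\rm SL}_2(\F_3)$. Now $\Qbar(C)$ is obtained from
$\Qbar(\lambda)$ by a tower of quadratic extensions, and $A_4$ has no subgroup
of index~$2$. So the group is still $A_4$ over $\Qbar(C)$. It is transitive, so
the cover is geometrically irreducible. It is nonabelian, while the geometric
fundamental group of~$C$ is abelian, so the cover is ramified.\qed

We can now prove Theorem~\ref{thm:explicit}.
By Proposition~\ref{prop:infinite}, infinitely many $t \in \Q$ satisfy the
stated conditions, and each of them is $t(c)$ for some $c \in C(\Q)$.
The $j$-invariant of $\EE/L$ is nonconstant, because $f/g$ is. Hence
Silverman's specialization theorem \cite[Theorem~C]{Silverman:spec} applies:
the map $\EE(L) \to \EE_c(\Q)$ is injective for all but finitely many
$c \in C(\Q)$.

For such $c$, Lemma~\ref{lem:rank} shows that $\EE_c(\Q)$ has rank at
least~$10$ for the first surface and at least~$8$ for the second. In the first
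case $\EE_c$ is the curve~(\ref{eq:famA}). In the second case the
curve~(\ref{eq:famB}) is $\EE'_c$, which is isogenous to $\EE_c$ over~$\Q$ and
so has the same rank. Lemma~\ref{lem:torsion} gives the torsion groups.
This proves Theorem~\ref{thm:explicit}, and with it Theorems \ref{thm:22}
and~\ref{thm:4}.\qed

\end{document}
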